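\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\def\g{\mathfrak g}
\def\Ca{\mathcal C}
\def\E{\mathcal E}
\def\1{{\bf 1}}
\def\la{\lambda}
\def\La{\Lambda}
\def\al{\alpha}
\def\ga{\gamma}
\def\om{\omega}
\def\si{\sigma}
\def\ot{\otimes}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\pf{\noindent{\it Proof.} }
\def\step#1{\smallskip\noindent{\it #1}}

\begin{document}

\title[Quantum group fusion categories and modular data]
{Quantum Group Fusion Categories are Determined by their Modular Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ca(\g,k)$ be the modular category of a simple Lie algebra $\g$ at level $k$. We show for all $\g$ and $k$ that a modular category with the same $S$ and $T$ matrices is equivalent to it. This includes the spin groups and all exceptional types. For large $k$ we deduce that every ribbon category with the fusion rules of $\Ca(\g,k)$ is a twist of one of its Galois conjugates.
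\end{abstract}
\maketitle

Kazhdan and Wenzl \cite{KW} proved that a tensor category with the fusion rules of $SU(N)_k$ comes from a quantum group, up to a twist. For ribbon categories, similar theorems were obtained for $O(N)$ and $Sp(N)$ in \cite{TW}, for $SO(N)$ in \cite{Co} and for $G_2$ in \cite{MW2}. The type $A$ result was recently refined and applied to vertex algebras in \cite{CGY} and \cite{LW}. These theorems rest on a good description of the algebras $\End(X^{\ot n})$ for a generating object $X$. For spinor representations such a description was given in \cite{Wdual}. But the fusion categories containing spinors, and those of types $F_4$, $E_6$, $E_7$ and $E_8$, have not been covered; see the discussion in \cite{MW2}.

The problem has a numerical part, which is to find the twists, and a categorical part, which is to show that the numerical data determine the category. The second part fails for general modular categories \cite{MS}. We solve it for every $\Ca(\g,k)$, and we solve the first part at large levels.

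\begin{main} Let $\g$ be a complex simple Lie algebra with weight lattice $P$ and root lattice $Q$.

(a) For every $k\geq 1$, a modular category with the modular data of $\Ca(\g,k)$ is ribbon equivalent to $\Ca(\g,k)$.

(b) There is a number $k_0(\g)$ with the following property. If $k\geq k_0(\g)$, every ribbon fusion category with the fusion rules of $\Ca(\g,k)$ is braided equivalent to a Galois conjugate of $\Ca(\g,k)$, twisted by an abelian $3$-cocycle of $P/Q$.
\end{main}

In the exceptional types we use no presentation of $\End(X^{\ot n})$. Instead we compare the braid matrices of the two categories entry by entry, going through the vertices of the fusion graph in the order of their lengths. Each vertex then has at most three neighbors which have not been seen before. So a suitable Reidemeister move gives an equation with at most three unknown terms. Changing a crossing multiplies these terms by twists, and this usually separates them. Twists were used in a related way in \cite{LR}, \cite{WE} and \cite{MW1}.

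The first two sections set up the path model and its combinatorics. The third section shows that the coefficients in our equations do not vanish. The comparison is carried out in the fourth section, and the Main Theorem is deduced in the fifth. The last section contains some remarks.

\section{Ribbon categories and paths}

\subsection{The categories $\Ca(\g,k)$}
We number the simple roots as in Bourbaki and put $\la_i=\langle\la,\al_i^\vee\rangle$. Long roots have square length 2. In the simply laced types all roots count as both long and short. Let $\tilde\al$ be the highest root, $\ell=k+h^\vee$ and $q^t=e^{\pi it/\ell}$.

The category $\Ca=\Ca(\g,k)$ is the quotient of the category of tilting modules of $U_q\g$ by the negligible morphisms \cite{AP}. It is modular and unitary (\cite{WC}, \cite{Xu}). Its simple objects $V_\la$ are labeled by the set $\La_k$ of dominant weights with $(\la,\tilde\al)\leq k$, and their twists are $\theta_\la=q^{(\la,\la+2\rho)}$. We have
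\begin{equation}\label{alcove}
0<(\la+\rho,\beta)<\ell\qquad\text{for $\la\in\La_k$ and all positive roots $\beta$.}
\end{equation}
As $\theta_\mu/\theta_\la=q^{(\la+\rho,\beta)+(\mu+\rho,\beta)}$ for $\mu=\la+\beta$, it follows that
\begin{equation}\label{distinct}
\theta_\la\neq\theta_\mu\qquad\text{if $\la,\mu\in\La_k$ differ by a root.}
\end{equation}
The multiplicity of $V_\mu$ in $V_\la\ot V_\nu$ is at most that of the weight $\mu-\la$ in $V_\nu$. By the Kac-Walton formula it equals 1 if this weight is extremal.

Until Section \ref{fusionrules}, $\Ca'$ denotes a modular category with the modular data of $\Ca$. Its simple objects $V'_\la$ thus have the same fusion rules, twists $\theta_\la$ and dimensions $d_\la$. We do not assume that $\Ca'$ is unitary. The two categories have the same Frobenius-Schur indicators $\nu_n$ \cite{NS}. They also have the same braiding eigenvalues on each isotypic component of $V_\la\ot V_\la$ (\cite{BJT}, \cite{NRW}).

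\subsection{Blocks}
Let $X$ be a simple object and $\si=c_{X,X}$. Put $\E(x,y)=\Hom(V_y,V_x\ot X)$. The algebra $\End(X^{\ot2})$ acts on the {\it block}
$$B(y,a)=\Hom(V_a,V_y\ot X^{\ot 2})=\bigoplus_x\E(y,x)\ot\E(x,a).$$
The weights $x$ which contribute are its {\it middle vertices}. We write $f_{xx'}$ for the components of an operator $f$ on the block. The double braiding of $V_y\ot X$ with $X$ is $\si D\si$, where $D$ is the double braiding of $V_y$ with $X$. Both are diagonal and given by twists. This yields the well-known formula
\begin{equation}\label{JM}
(\si^{-1})_{xx'}=\frac{\theta_x\theta_{x'}}{\theta_y\theta_a}\,\si_{xx'}.
\end{equation}

\subsection{Towers}
The following is a version of the reconstruction argument in \cite{KW} and \cite{TW}.

\begin{lemma}\label{tower}
Let $\phi_n:\End(X^{\ot n})\to\End(X'^{\ot n})$ be algebra isomorphisms with $\phi_{n+1}(a\ot1)=\phi_n(a)\ot1$ and $\phi_n(\si_i)=\si_i'$. Assume that $\phi_r$ maps some idempotent with image $\1$ to an idempotent with image $\1$. Then the subcategories generated by $X^{\ot r}$ and $X'^{\ot r}$ are ribbon equivalent. The same holds for those generated by $X$ and $X'$, provided that $\Hom(X^{\ot m},X^{\ot n})=0$ for $m\not\equiv n$ mod $r$.
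\end{lemma}

\pf As $1\ot a$ is conjugate to $a\ot1$ by a braid, the $\phi_n$ respect tensor products. Write the two idempotents as $\iota\pi$ and $\iota'\pi'$ with $\pi\iota=\pi'\iota'=1$. For $f:X^{\ot m}\to X^{\ot n}$ and $N=n+ri=m+rj$ put
$$\tilde f=(1\ot\iota^{\ot i})f(1\ot\pi^{\ot j}),\qquad F(f)=(1\ot\pi'^{\ot i})\phi_N(\tilde f)(1\ot\iota'^{\ot j}).$$
Then $F$ is independent of $N$, multiplicative, and bijective on Hom spaces. It respects tensor products, because $\widetilde{f\ot1}$ is obtained from $\tilde f\ot1$ by multiplying with braids. Finally, a braided equivalence between categories with positive dimensions is ribbon.\qed

\section{Fusion graphs}

\subsection{Generating objects}\label{generators}
In Sections 2--4 we consider the types in the table below, with $k\geq2$, and with $k\geq4$ for $E_8$. Let $X=V_\om$, where $\om=\om_o$ is the fundamental weight of the node $o$.
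$$\begin{array}{c|c|l|l}
\g&o&X\ot X&c_0,\ c_1,\ c_2\\ \hline
D_r,\ r\geq4&1&Y_0+Y_1+\1&q,\ -q^{-1}\\
E_6&6&Y_0+Y_1+Y_2&q^{4/3},\ -q^{-2/3},\ q^{-26/3}\\
E_7&7&Y_0+Y_1+Y_2+\1&q^{3/2},\ -q^{-1/2},\ q^{-21/2}\\
E_8&8&Y_0+Y_1+Y_2+X+\1&q^2,\ -1,\ q^{-12}\\
F_4&4&Y_0+Y_1+Y_2+X+\1&q,\ -1,\ -q^{-3}\\
G_2&1&Y_0+Y_1+X+\1&q^{2/3},\ -1
\end{array}$$
Here $Y_0,Y_1,Y_2$ have the highest weights $2\om$, $2\om-\al_o$, $\om_1$, and $\si$ acts on $Y_i$ by $c_i$. In each row the numbers $c_i^2$ are distinct. We call all types except $E_6$ {\it self-dual}, and the last three {\it trivalent}. In the trivalent types the $c_i$ also have distinct imaginary parts.

The nonzero weights of $X$ form one Weyl group orbit $\mathcal O$. It consists of the shortest nonzero vectors in $\om+Q$. The weight 0 occurs only in the trivalent types, where $\mathcal O$ is the set of short roots.

Let $\La\subset\La_k$ label the summands of the powers of $X$. In the self-dual types we call $x,y\in\La$ {\it adjacent}, or {\it neighbors}, if $\E(x,y)\neq0$. For $x\neq y$ this means $y-x\in\mathcal O$, and then $\dim\E(x,y)=1$. The elements of $\E(x,x)$ are called {\it loops}. For $D_r$ and $E_7$ the graph is bipartite.

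\subsection{Parents and children}
Let $x\in\La$, with $x\neq0$ in the self-dual types. The {\it parent} $\bar x$ is the dominant weight conjugate to $x-\om$, and $x$ is a {\it child} of $\bar x$.

For a subdiagram $J$, let $\ga_J$ be the lowest weight in the orbit of $\om$ under the Weyl group of $J$. Let $J(x)$ be the connected component of $o$ in $\{i:x_i=0\}$; it is empty if $x_o>0$. Then $\bar x=x-\ga_{J(x)}$.

\begin{lemma}\label{parent}
(a) If $\E(y,x)\neq0$, then $\bar x\leq y$ in the dominance order. In particular $\bar x\in\La$, and $|\bar x|<|y|$ unless $y=\bar x$.

(b) If $y-x\in\mathcal O$, then $\bar y-\bar x\in\mathcal O\cup\{0\}$.

(c) In the self-dual types, $|\bar x|<|x|$.

(d) In the trivalent types, if $y-x$ is a positive short root, then $\bar y=\bar x$ or $|\bar y|>|\bar x|$.
\end{lemma}

\pf In (a), $x-\om$ is a weight of $V_y$. Passing to dominant representatives preserves classes mod $Q$ and does not increase distances; this gives (b). Part (c) says $2(x,\om)>(\om,\om)$, which is clear from the lists of fundamental weights. For (d), let $\beta=y-x$. Then
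$$|\bar y|^2-|\bar x|^2=(\beta,\beta)\big(\langle x-\om,\beta^\vee\rangle+1\big)\geq0,$$
with equality only if $y-\om=s_\beta(x-\om)$.\qed

\smallskip
We call $p+\om$ the {\it Cartan child} of $p$. A child $x$ is a {\it path child} with {\it end node} $j$ if $J(x)$ is of type $A$, running from $o$ to $j$. In this case $p_j=1$, and $p_i=0$ for the other $i\in J(x)$. Moreover $x$ differs from $p+\om$ by a short root.

\begin{lemma}\label{children}
The children of $p$ are among $p+\om$ and a single path child, except in the following cases. There they are those of the three listed weights which lie in $\La$.
$$\begin{array}{c|l|l|l|l}
&\g&p&\text{far pair}&\text{third child}\\ \hline
{\rm I}&E_r,F_4&\om+n\om_1&p+\om,\ \ (n+1)\om_1&p+\om-\al_o\\
{\rm II}&E_r&\om_2+\om_3+n\om_1&2\om_3+n\om_1,\ \ 2\om_2+(n+1)\om_1&p+\om\\
{\rm II}&D_r&\om_{r-1}+\om_r&2\om_r,\ \ 2\om_{r-1}&p+\om\\
{\rm III}&E_r&\om_1+\om_2&\om_1+\om_3,\ \ 2\om_2&p+\om\\
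{\rm IV}&E_6&\om_1&p+\om,\ \ 0&\om_2
\end{array}$$
Two children differ by a short root unless they form a far pair. In the self-dual types all children of $p$ have distinct twists, except for the far pair in case {\rm II}, which we denote by $a_+,a_-$.
\end{lemma}

\pf If $x$ is a child and $J=J(x)$, then $p$ agrees with $-\ga_J$ on $J$. Apart from the empty set and the paths, $J$ can only be the complement of the node 1 in $E_r$ or $F_4$, with $\ga_J=\om_1-\om$, or all of $E_6$. Two path children must end on different branches of the diagram. This gives the list.

By \eqref{distinct} it remains to compare the twists of the far pairs in $E_7$ and $E_8$. We have $\theta_{p+\ga}/\theta_{p+\ga'}=q^{2(p+\rho,\ga-\ga')}$, and the inner product is $2r-2$, $0$ and $1$ in the cases I, II and III.\qed

\subsection{Old and new vertices}\label{oldnew}
Consider a self-dual type. Fix a total order $\prec$ on $\La$ which refines the order by length. Then $\bar x$ is the first neighbor of $x$.

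Given $p\neq0$, we call $x$ {\it old} if $x=0$ or $\bar x\prec p$, and {\it new} if $\bar x=p$. We shall use the following facts constantly. The vertex $p$ is old. All neighbors of a vertex $s\prec p$ are old. All neighbors of $p$ are old or new.

\begin{lemma}\label{far}
Let $z\neq p$ be an old vertex adjacent to both members of a far pair of new vertices. Then $\g=E_8$, we are in case {\rm II} or {\rm III}, and $z$ is adjacent to $p$.
\end{lemma}

\pf Let the pair be $p+\ga$, $p+\ga'$. For $D_r$ we have $\ga'=-\ga$, so $p$ is the only common neighbor. Otherwise $(\ga,\ga')=-\frac12$ for $E_7$, and $(\ga,\ga')=0$ for $E_8$ and $F_4$. The weight $z^*=p+\ga+\ga'$ is not old, because $|p+\ga-\om|=|p+\ga'-\om|=|p|$ implies
$$|z^*-\om|^2=|p|^2+2(p,\om)-(\om,\om)+2(\ga,\ga')>|p|^2.$$
For $E_7$ there are no common neighbors besides $p$ and $z^*$. For $E_8$ and $F_4$ the common neighbors are vertices of a cross-polytope whose edges are short roots, with $z^*$ opposite to $p$. Hence $z$ is adjacent to $p$.

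In case I we would have $z=(n+1)\om_1+\beta$, for a short root $\beta$ with $\beta_i\geq0$ for $i\neq1$ and $(\beta,2\om-\om_1)=(\om,\om)$. These roots are $\om$, $2\om-\al_o-\om_1$ and $\om-\om_1$. They give $z^*$, the third child and $p$.\qed

\section{Nonvanishing results}

This section only concerns $\Ca$. We calculate with $U_q\g$-modules and pass to the quotient at the end. An intertwiner $\Phi:V_\mu\to V_\la\ot U$ satisfies $\Phi v_\mu=v_\la\ot\langle\Phi\rangle+\ldots$, where the omitted terms have lower weight in the first factor. It is determined by its {\it expectation value} $\langle\Phi\rangle$. We write $u_\beta\in X$ for a nonzero vector of weight $\beta\in\mathcal O$, and $U_J$ for the subalgebra belonging to $J$.

\subsection{Extremal paths}

\begin{lemma}\label{extremal}
Let $y,x,a\in\La$ with $x-y,\,a-x\in\mathcal O$ and $a\neq y$. Let $Y$ be the summand of $X^{\ot2}$ with extremal weight $a-y$. Then the projection $P_Y$ has rank one on $B(y,a)$, and it does not annihilate the path through $x$.
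\end{lemma}

\pf The space $\Hom(V_a,V_y\ot Y)$ is one-dimensional, both for $U_q\g$ and in $\Ca$. Let $\psi:X^{\ot2}\to Y$ be the projection. We must show that the composite
$$V_a\to V_x\ot X\to V_y\ot X^{\ot2}\to V_y\ot Y$$
is nonzero. Its expectation value is the specialization of the one for generic $q$. The latter is $\psi\mathcal J(a)(u_{x-y}\ot u_{a-x})$, where $\mathcal J$ is the fusion matrix of \cite{EV}. The intertwiners $M_{\mu+\ga}\to M_\mu\ot X$ of Verma modules which define it are regular at our weights. Indeed, a pole along $\langle\mu+\rho,\beta^\vee\rangle=n$ requires $\ga+n\beta$ to be a weight of $X$. As $\ga$ is extremal, this forces $\langle\mu+\ga+\rho,\beta^\vee\rangle\leq0$.

We use two properties of the dynamical Weyl group operators $A_w$ from \cite{EV}, Sections 3 and 4. First, they commute with $\psi$ and satisfy
$$A_w(a)\mathcal J(a)(u_{x-y}\ot u_{a-x})=\mathcal J(w\cdot a)\big(A_w(x)u_{x-y}\ot A_w(a)u_{a-x}\big).$$
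Secondly, $A_w(\mu)$ maps the extremal vector of weight $\mu-\nu$ to a multiple of the one of weight $w(\mu-\nu)$. The coefficient is, up to a sign and a power of $q$, a product of quotients $[\langle\nu+\rho,\beta^\vee\rangle]_\beta/[\langle\mu+\rho,\beta^\vee\rangle]_\beta$. By \eqref{alcove} it is finite and nonzero at our $q$ if $\mu,\nu\in\La_k$.

Choose $w$ such that $w(a-x)=\om$ and $w(a-y)$ is dominant. This is possible, as the stabilizer of $\om$ is transitive on the weights in $\mathcal O$ having a given inner product with $\om$. Since $\mathcal J$ fixes $X\ot u_\om$ pointwise, it remains to see that $\psi(u_{w(x-y)}\ot u_\om)\neq0$. Now $X\ot u_\om$ generates $X^{\ot2}$ under the lowering operators. Hence its image contains the highest weight vector of $Y$.\qed

\smallskip
We call $B(y,a)$ {\it long} if $a-y\notin\mathcal O\cup\{0\}$. Only the $Y_i$ contribute to a long block. If only $Y_i$ and $Y_j$ do, then $(\si-c_i)(\si-c_j)=0$ and \eqref{JM} give
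\begin{equation}\label{quadratic}
\Big(1+c_ic_j\frac{\theta_x^2}{\theta_y\theta_a}\Big)\si_{xx}=c_i+c_j\neq0.
\end{equation}
So in this case the diagonal entries are nonzero, and they are the same in $\Ca$ and $\Ca'$.

Let $J$ be empty or a proper connected subdiagram containing $o$, and assume that $a$ and $z=a-\ga_J$ lie in $\La$. Let $\iota:V_a\to V_z\ot X$ be an embedding with left inverse $\pi$. Then $\iota v_a=\sum n_\beta\ot u_\beta$, where $\beta$ runs through the $J$-orbit of $\om$. Define numbers $\pi_\beta$ by $\pi(n_\beta\ot u_\beta)=\pi_\beta v_a$. We have
\begin{equation}\label{prob}
\sum\pi_\beta=1,\qquad\pi_{\ga_J}\neq0,\qquad\text{and all $\pi_\beta\neq0$ if $J=J(a)$.}
\end{equation}
The second statement holds as $\langle\iota\rangle\neq0$ and $v_z\ot X$ generates $V_z\ot X$. For the third, $\iota v_a$ and $\pi$ are nonzero invariant tensors for two simple $U_J$-modules, hence nondegenerate.

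\begin{corollary}\label{nonzero}
(a) All off-diagonal entries of $\si$ in a long block are nonzero.

(b) In a self-dual type, let $a$ be a child of $p\neq0$. Then $\si_{pp}\neq0$ in $B(\bar p,a)$.
\end{corollary}

\pf (a) By Lemma \ref{extremal} and unitarity, all entries of $P_Y$ are nonzero. On a long block $P_Y$ is a linear combination of $1$ and $\si^{\pm1}$. Now use \eqref{JM}.

(b) The block is long, as $\bar p\prec p$. Let $a=p+\ga$. If $\ga\neq\om$, then $|a-2\om|^2=|\bar p|^2+2(\om-\ga,\om)>|\bar p|^2$. So $a-2\om$ is not a weight of $V_{\bar p}$. Hence $Y_0$ does not contribute, and \eqref{quadratic} applies.

If $\ga=\om$, the path is given by the vector $\iota v_p\ot u_\om$. One of the maps $\si^{\pm1}$ sends each $u_\beta\ot u_\om$ to a nonzero multiple of $u_\om\ot u_\beta$. Its diagonal entry therefore is a nonzero multiple of the number $\pi_\om$ for $V_p\subset V_{\bar p}\ot X$.\qed

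\subsection{Loops}
Consider a trivalent type. As $\nu_3(X)=1$, we have a rotation invariant vertex $m:X^{\ot2}\to X$. We scale it so that its rotation $m^*:X\to X^{\ot2}$ satisfies $mm^*=1$. A neighbor $z\neq a$ of $a$ defines the loop
$$\xi_z=(\pi\ot1)(1\ot m^*)\iota\ \in\ \E(a,a).$$
A loop $\xi$ at $p$ defines $\hat\xi=(1\ot m)(\xi\ot1)\in\End(V_p\ot X)$. For $x\neq p$ let $\hat\xi(x)$ be its eigenvalue on $V_x$.

The zero weight space of $X$ has the basis $t_i=F_iu_{\al_i}$, with $\al_i$ short. We have $E_jt_i=A_{ji}u_{\al_j}$, where $A$ is the sum of $[2]\cdot1$ and the adjacency matrix of the short nodes (\cite{Ja}, Chapter 5A). As $[2]$ exceeds the norm of this tree, $A^{-1}$ exists and has no zero entries. So there is a basis $(h_i)$ with $E_jh_i=\delta_{ij}u_{\al_j}$, and $h_o$ involves every $t_i$. The expectation values of the intertwiners $V_a\to V_a\ot X$ lie in the span of the $h_i$ with $a_i>0$. By counting dimensions they fill it.

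\begin{lemma}\label{loops}
Let $a$ be a child of $p$.

(a) The space $\E(a,a)$ is spanned by the $\xi_z$ with $z$ an old neighbor of $a$. All such $z$ satisfy $z\prec a$. (For $a=\om$ this means $z=0$.)

(b) There is a linear form $\epsilon$ such that $\hat\xi(p+\om)=\epsilon(\langle\xi\rangle)$ for all loops $\xi$ at $p$. If $a$ is a path child with end node $j$ and $\langle\xi\rangle=h_i$, then $\hat\xi(a)\neq\epsilon(h_i)$ exactly when $i=j$.
\end{lemma}

\pf Let $u_\beta\ot h(\beta)$ be the component of $m^*u_\beta$ with first factor of weight $\beta$. Then $h(\om)=\langle m^*\rangle$ is a nonzero multiple of $h_o$. Assume $\beta_i=1$, and let $c$ be the coefficient of $u_{\beta-\al_i}\ot u_{\al_i}$ in $m^*u_\beta$ (with $c=0$ for long $\al_i$). Applying $F_i$ shows that $h(\beta-\al_i)-h(\beta)$ is a nonzero multiple of $ct_i$. Applying $E_i$ shows that $c\neq0$ if and only if $E_ih(\beta)\neq0$. By induction, $c\neq0$ at each step along a path of short nodes starting at $o$.

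For $z=a-\ga_J$ we have $\langle\xi_z\rangle=\sum\pi_\beta h(\beta)$. So \eqref{prob} gives
\begin{equation}\label{expect}
\langle\xi_z\rangle\ \in\ h(\om)+{\rm span}\{t_i:i\in J\}.
\end{equation}
If $J$ is a path of short nodes ending in $j$, then $t_j$ occurs in $\langle\xi_z\rangle-h(\om)$ with nonzero coefficient.

(a) The statement $z\prec a$ follows from Lemma \ref{parent}(d). We prove the spanning statement by induction, the case $a=\om$ being clear. Let $J=J(a)$. We must obtain each $h_i$ with $a_i>0$.

First let $i\neq o$ be a node not joined to $J$. Then $p_i=a_i>0$, so there is a loop $\xi$ at $p$ with $\langle\xi\rangle=h_i$. As $h_i$ is $U_J$-invariant, the loop $(\pi\ot1)(1\ot\si)(\xi\ot1)\iota$ at $a$ again has expectation value $h_i$. By induction $\xi$ is a combination of loops $\xi_y$ with $y\prec p$. Sliding the strand across the vertex of $\xi_y$ expresses the loop at $a$ by loops $\xi_x$ with $x$ adjacent to $y$. These $x$ are old.

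It remains to treat the short nodes joined to $J$, or the node $o$ if $J$ is empty. By \eqref{expect}, $\langle\xi_p\rangle$ is a nonzero vector in the span of the corresponding $h_i$. This suffices unless there are two such nodes. Then $\g=E_8$, and $J=\{4,\ldots,8\}$ or $J=\{3,\ldots,8\}$. Let $J'=J\cup\{2\}$ and $J'=J\cup\{1\}$ respectively. The weight $z=a-\ga_{J'}$ lies in $\La$. It is not a child of $p$, as $z-p$ is $\al_2$ or $\al_1$. So it is old by Lemma \ref{parent}(d). By \eqref{expect}, $\langle\xi_z\rangle$ lies in the same plane and is independent of $\langle\xi_p\rangle$.

(b) Define $\epsilon$ by $m(h\ot u_\om)=\epsilon(h)u_\om$; this gives the first claim. Let $J=J(a)$. The operator $\hat\xi$ preserves $U_Jv_p\ot U_Ju_\om$. This is the sum of two simple $U_J$-modules, with highest weights $p+\om$ and $a$.

If $i\neq j$, then $h_i$ is $U_J$-invariant and $\hat\xi$ is a scalar on this space. If $i=j$, choose $\beta$ in the $J$-orbit of $\om$ with $\beta_j=1$. The component of $\hat\xi(F_jv_p\ot u_\beta)$ in $v_p\ot X$ is a nonzero multiple of $v_p\ot m(u_{-\al_j}\ot u_\beta)$. This is nonzero, by the statement $c\neq0$ above with the tensor factors interchanged. So $\hat\xi$ is not a scalar.\qed

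\section{Comparison of braid representations}

\subsection{Matchings}
A {\it matching} of an edge $(x,y)$ is an isomorphism $\E(x,y)\to\E'(x,y)$. We call a quantity {\it known} if it is the same in $\Ca$ and $\Ca'$ under the matchings chosen so far.

\begin{lemma}\label{longblock}
Let the edges of a long block $B(y,a)$ be matched. Assume that the off-diagonal entries of $\si$ in the row and the column of one middle vertex $x$ are known. Then $\si$ is known on the whole block.
\end{lemma}

\pf Let $e_1,e_2,e_3$ be the elementary symmetric functions of $c_0,c_1,c_2$, with $c_2$ generic if there is no $Y_2$. Put $s=\si_{xx}$ and $\tau=\theta_x^2/\theta_y\theta_a$. Take the $(x,x)$ entries of
$$\si\si^{-1}=1,\qquad\si^2=e_1\si-e_2+e_3\si^{-1},\qquad e_3\si^{-2}=\si-e_1+e_2\si^{-1}.$$
They show that $s^2$, $(e_1+e_3\tau)s$ and $(1+e_2\tau)s$ are known. As $e_1e_2-e_3=\prod_{i<j}(c_i+c_j)\neq0$, so is $s$.

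Hence the row and the column $x$ of $P_Y$ are known. This matrix has rank one and no zero entries, so all of it is known. It determines the off-diagonal entries of $\si$ by \eqref{JM}. The diagonal entries then follow, since $\si P_Y$ is a known multiple of $P_Y$.\qed

\subsection{Cells}
We now consider the self-dual types. For $E_7$ we change the spherical structure of both categories by the sign of the grading, so that the duality of $X$ becomes symmetric. This does not affect \eqref{JM}.

Let $e\in\End(X^{\ot2})$ be the product of cup and cap. In the trivalent types let $I=m^*m$, and let $H=(1\ot m)(m^*\ot1)$ be its rotation. In the other types put $I=H=0$. We identify $\End(X^{\ot2})$ with $\End(X'^{\ot2})$ via the labels of the minimal idempotents.

\begin{lemma}\label{skein}
The elements $1,e,I,\si,\si^{-1}$ span $\End(X^{\ot2})$. They and $H$ are the same in $\Ca$ and $\Ca'$. In the trivalent types $1,e,I,H,H^2$ also span, and
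$$\si-\si^{-1}=\kappa_1(1-e)+\kappa_2(I-H)\qquad\text{with }\kappa_2\neq0.$$
\end{lemma}

\pf Only the statements involving $H$ need proof. Rotation interchanges $1$ with $e$ and $\si$ with $\si^{-1}$, and it preserves the trace form. These four elements are independent, and the form is nondegenerate on their span by unitarity of $\Ca$.

The orthogonal complement is zero for $G_2$. For $E_8$ and $F_4$ it is a line, on which rotation acts by its trace $\nu_4(X)$. This sign is $+1$, as it is at $q=1$. So rotation is the same map in both categories, and its $(-1)$-eigenspace is spanned by $1-e$ and $\si-\si^{-1}$.

This eigenspace contains $I-H$. By Lemma \ref{loops}(b) for $p=\om$, the eigenvalues of $H$ on $Y_0$ and $Y_1$ differ. So $I-H$ is not a multiple of $1-e$, which gives the relation. It follows that $H$ has distinct eigenvalues on all $Y_i$, whence the second spanning set.\qed

\smallskip
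We use the standard description of diagrams by labeled regions; see e.g. \cite{Tu}. A morphism $X^{\ot n}\to\1$ and a closed path $(x_1,\ldots,x_n)$ define a multilinear form on the spaces $\E(x_i,x_{i+1})$, by composing and taking the trace. The cap gives a nondegenerate pairing of $\E(x,y)$ with $\E(y,x)$. From now on matchings are required to preserve these pairings.

The forms $W(a,b,c,d)$ of a crossing and $T(a,b,c)$ of the vertex $m$ are called {\it cells}. They are zero unless consecutive vertices are adjacent. The form of any diagram is obtained by contracting its cells and summing over the labels $x$ of the interior regions, with weights $d_x$. Up to dimension factors, $W(a,b,c,d)$ is the entry $\si_{bd}$ of $B(a,c)$, and also an entry of $B(b,d)$.

By \eqref{JM} the cells of the two crossings differ only by the factor $\tau=\theta_b\theta_d/\theta_a\theta_c$. We denote both by $W$. Reversing the cyclic order gives the mirror image of a cell. Each argument below also applies to mirror images, and we do not distinguish these in the notation.

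We need three relations, which hold with the same coefficients in both categories. In the trivalent types, Lemma \ref{skein} gives
\begin{equation}\label{R1}
(1-\tau)W(a,b,c,d)=\kappa_2\big(T(a,b,c)T(a,c,d)-T(a,b,d)T(b,c,d)\big)+\ldots,
\end{equation}
where the omitted terms are pairings, present only if $a=c$ or $b=d$. Sliding a strand over a vertex gives
\begin{equation}\label{R2}
T(a,b,z)W(a,z,s,p)=\sum_w d_w\,W(a,b,w,p)W(b,z,s,w)T(p,w,s).
\end{equation}
Finally, we can slide a strand over a crossing of either sign. So for {\it two consecutive} integers $j$ we have
\begin{multline}\label{R3}
\sum_x d_x\theta_x^j\,W(x,z,y,z')W(x,z',s,p)W(x,z,w,p)\\
=\sum_v\kappa_{v,j}\,W(v,w,z,y)W(v,s,z',y)W(v,s,p,w),
\end{multline}
where the $\kappa_{v,j}$ are products of dimensions and twists.

\begin{lemma}\label{coeff}
Fix $p\neq0$, and let $a,b$ be new. The following holds in $\Ca$.

(a) $W(a,z,\bar z,p)\neq0$ for each old neighbor $z$ of $a$.

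(b) No nonzero vector in $\E(a,b)$ is annihilated by all $T(a,b,z)$ with $z$ old. The same holds for the cells $W(a,b,w,p)$ with $w$ old.

(c) If $a\neq b$ are adjacent, then $W(a,b,p,p)\neq0$. For $E_8$ and $b=p+\om$, the cells $W(a_\pm,b,p,p)$ are independent as functions of the loop at $p$.

(d) Let $z\neq p$ be old, and let $x$ run through its new neighbors. Assume $\sum_x\theta_x^j\la_xW(x,z,w,p)=0$ for two consecutive $j$ and for $w=\bar z$ and $w=p$. Then all $\la_x$ are zero.
\end{lemma}

\pf By Lemma \ref{parent}(b), $p$ is a middle vertex of $B(\bar z,a)$. This block is long as $\bar z\prec p$. So (a) is Corollary \ref{nonzero}.

By Lemma \ref{extremal} with $Y=X$, the cell $T$ is nonzero on every triangle with three distinct vertices. The first statement in (b) follows from this for $a\neq b$, with $z=p$, and from Lemma \ref{loops}(a) for $a=b$. The second statement follows from the first, by (a) and \eqref{R2} with $s=\bar z$.

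By \eqref{R1}, the value of $W(a,b,p,p)$ on a loop $\xi$ is a fixed nonzero multiple of $\hat\xi(a)-\hat\xi(b)$. If one of $a,b$ is the Cartan child, (c) follows from Lemma \ref{loops}(b). Otherwise we are in case I, and $B(\bar p,a)$ and $B(\bar p,b)$ are one-dimensional. For $\xi=\xi_{\bar p}$ the two values then are the eigenvalues of $H$ on $Y_1$ and $Y_2$, which differ.

(d) If $z$ is not adjacent to a far pair, there are at most two terms. Their twists are distinct, so (a) suffices. Otherwise Lemma \ref{far} applies. By \eqref{R1}, a combination of the two equations reads
$$\sum_x\theta_x^j\la_x\big(T(x,z,w)T(x,w,p)-T(x,z,p)T(z,w,p)\big)=0.$$
Put $\la'_x=\theta_x^j\la_xT(x,z,p)$. For $w=\bar z$ the first product vanishes, and we get $\sum\la'_x=0$. For $w=p$ we then get $\sum\la'_x\hat\xi(x)=0$ for all loops $\xi$. The far pair consists of two path children with different end nodes. So Lemma \ref{loops}(b) gives $\la'_x=0$ for both of them, and hence for all $x$.\qed

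\subsection{The induction}

\begin{theorem}\label{selfdual}
In the self-dual types, all edges can be matched in such a way that all cells are known.
\end{theorem}

\pf We prove the following by induction on $p\neq0$. {\it The edges between old vertices can be matched so that all cells with old vertices are known, except possibly the constant cells $W(x,x,x,x)$ with $x\succeq p$.}

For $p=\om$ the old vertices are $0$ and $\om$. We match identity maps, cups and vertices with each other, and the claim follows from Lemma \ref{skein}.

Now assume the claim for $p$. We have to determine $W(p,p,p,p)$, and all cells which contain new vertices other than the constant cells $W(a,a,a,a)$. We match the edges from $p$ to its children arbitrarily.

\step{Step 0: Gram matrices.} All middle vertices of a block $B(p,z)$ are old or new, and we speak of its old and its new part. For new $x$, let $G_x$ be the operator on the old part with entries $\si_{yx}\si_{xy'}$. Assume that the cells $W(p,y,z,y')$ and $T(y,y',z)$ are known for all old $y,y'$.

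By Lemma \ref{skein}, the compressions of $\si^{\pm1}$ and $\si^{\pm2}$ to the old part are then known. Write out the products $\si\si$, $\si\si^{-1}$ and $\si^{-1}\si^{-1}$, using \eqref{JM}. We see that $\sum_x\theta_x^jG_x$ is known for $j=0,1,2$. By Lemma \ref{children} each $G_x$ is known, except that we only obtain $G_{a_+}+G_{a_-}$ if both $a_\pm$ are middle vertices.

For $E_8$ these two can be separated. Let $y_0=2\om_2+n\om_1$. By the proof of Lemma \ref{loops}(a), a combination $\xi$ of the loops $\xi_{\bar p}$ and $\xi_{y_0}$ at $p$ has expectation value $h_2$. So $\hat\xi(a_+)\neq\hat\xi(a_-)$. These two numbers are combinations of diagonal entries of $H$ in the blocks $B(\bar p,a_\pm)$ and $B(y_0,a_\pm)$. These blocks are long and of dimension at most 2, so the numbers are known by \eqref{quadratic}. As $\hat\xi$ has trace zero, $\hat\xi(p+\om)$ is known as well.

By naturality, the $(y,y')$ entry of $\si(\hat\xi\ot1)\si^{-1}$ is given by $W(p,p,y,y')T(y,y',z)$. So this entry of $\sum\theta_x\hat\xi(x)G_x$ is known, and hence that of each $G_x$. For $y=y'=p$ this requires $W(p,p,p,p)$ to be known.

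\step{Step 1: Edges from new to old vertices.} Let $z\neq p$ be an old neighbor of the new vertex $a$. By Step 0 and Lemma \ref{far}, the row and the column $\bar z$ of $G_a$ are known. Their common entry is nonzero by Lemma \ref{coeff}(a). We match the edge $(a,z)$ so that $\si_{a\bar z}$ becomes known. Then $W(a,z,y,p)$ is known for all old $y$.

\step{Step 2: Cells with one new vertex $a$.} First consider $W(a,z,y,z')$, where $z,z'\neq p$ and $z,y,z'$ are not all equal. Use \eqref{R3} with $s=\overline{z'}$ and $w\in\{\bar z,p\}$. As $s\prec p$, all $v$ are old. No constant cell occurs. So everything in the equation is known except the cells $W(x,z,y,z')$ with $x$ new. Subtracting the equations for $\Ca$ and $\Ca'$, we see from Lemma \ref{coeff}(d) and (a) that these are known too.

Next let $y\prec p$ be a neighbor of $p$. The block $B(y,a)$ is long and its middle vertices are old. It is known by Step 1 and Lemma \ref{longblock}. In particular $W(a,p,y,p)$ is known.

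In the trivalent types this also determines $\hat\xi_y(a)=H_{pp}$. These loops $\xi_y$ span $\E(p,p)$ by Lemma \ref{loops}(a), so $T(a,p,p)$ is known. The cells $T(a,b,z)$ with $b,z$ old and $b\neq p$ follow from \eqref{R2} with $s=\bar z$. Then \eqref{R1} and \eqref{distinct} give $W(a,z,z,z)$. All cells $T(x,p,p)$ are now known. As $\si$ is a combination of $1,e,I,H$ and $H^2$, so is $W(p,p,p,p)$.

It remains to treat $W(a,p,y,p)$ for old $y\succ p$. Step 0 now applies to $B(p,p)$ and gives $\si_{ya}\si_{a\bar p}$. The second factor is known and nonzero. So we are done, except for $a=a_\pm$ in the types $D_r$ and $E_7$. There we know the sum of the two products, and it suffices to find one of the two cells.

The cell $W(a_\pm,p,y,p)$ is a diagonal entry of $B(y,a_\pm)$. It is known by \eqref{quadratic}, unless $\g=E_7$ and $a_\pm-y$ is a root. If this happens for both signs, then $(y-p,\om_1)=1$. The only such old neighbor of $p$ is $y=\om_4+(n+1)\om_1$. For this $y$ use \eqref{R3} with $(z,y,z',s,p,w)$ replaced by $(p,a_\pm,p,\bar p,\bar y,\bar p)$. All $x$ and $v$ are old. The only unknown term has $x=y$, and its coefficient is nonzero by Corollary \ref{nonzero}(a).

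\step{Step 3: Cells $W(a,z,b,z')$ with $a,b$ new and $z,z'$ old.} If $z\neq p$, use \eqref{R3} with $y=b$, as at the beginning of Step 2. Apart from the cells to be determined, all cells in it have at most one new vertex. The case $z'\neq p$ is symmetric.

Let $z=z'=p$. The difference $\Delta$ of the operators $\si$ of $\Ca$ and $\Ca'$ on $B(p,p)$ is supported on the new part $N$. Let $n_\pm$ be the projections to $N$ of the columns $\bar p$ of $\si^{\pm1}$. The row and the column $\bar p$ of $\si^{\pm1}$ and $\si^2$ are known. So $\Delta n_\pm=0$ and, by unitarity of $\Ca$, the range of $\Delta$ is orthogonal to $n_\pm$.

By Corollary \ref{nonzero}(b), \eqref{JM} and Lemma \ref{children}, the vectors $n_\pm$ span a subspace of codimension at most one in $N$. Hence $\Delta$ is a multiple of a projection. The trace of $\si$ on a block is determined by its eigenvalues and the fusion rules. So $\Delta=0$.

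This finishes the bipartite types, where new vertices are not adjacent.

\step{Step 4: Edges between new vertices.} Let $a,b$ be new and adjacent, possibly equal. By Step 0 for $B(p,b)$, the operator $G_a$ is known. By Lemma \ref{coeff}(b) it factors in $\Ca$ as a surjection onto $\E(a,b)$ followed by an injection. As $\E'(a,b)$ has the same dimension, there is a unique isomorphism $g_{ab}:\E(a,b)\to\E'(a,b)$ which makes all $W(a,b,w,p)$ with $w$ old known. Here the dual isomorphism is used for the mirror images.

We claim that $W(a,b,y,z')$ is known with respect to $g_{ab}$ for all old $y,z'$. We may assume $z'\neq p$. Use \eqref{R3} with $z=b$, with any old $w$ and with $s\in\{\overline{z'},p\}$. The right side and the terms with $x$ old are known by Steps 2 and 3. The claim follows from Lemma \ref{coeff}(d), applied to $z'$, and Lemma \ref{coeff}(b).

Taking $y=p$, we see that the dual of $g_{ab}$ has the defining property of $g_{ba}$. So the $g_{ab}$ preserve the pairings, and we take them as our matchings. By \eqref{R2} with $s=\bar z$, the cells $T(a,b,z)$ with $z$ old are known.

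\step{Step 5: Cells with three new vertices.} Let $a,b$ be new and $y$ old. For new $x$, let $\Delta_x$ be the difference of the cells $W(x,b,a,y)$ of $\Ca$ and $\Ca'$. By \eqref{R3} and the previous steps,
\begin{equation}\label{three}
\sum_{x\ \rm new}d_x\theta_x^j\,\Delta_x\,W(x,y,\bar y,p)W(x,b,w,p)=0
\end{equation}
for all old $w$ and two consecutive $j$.

First assume that $b$ has at most one new neighbor besides itself. Then there are at most two terms, with distinct twists. So $\Delta_x=0$ by Lemma \ref{coeff}(a),(b). By \eqref{R1}, $T(x,b,a)T(x,a,y)$ is known for all old $y$. Hence so is $T(x,b,a)$, by Lemma \ref{coeff}(b).

Otherwise the two other new vertices form a far pair, and the first case applies to them. So all cells $T$ are known, except possibly $T(b,b,b)$. By \eqref{R1} we have $\Delta_x=0$ unless $x=a=b$ or $\theta_x\theta_a=\theta_b\theta_y$.

If $a=b$, this leaves only $x=b$, by \eqref{distinct}. Then \eqref{three} gives $\Delta_b=0$, and $T(b,b,b)$ follows as before. If $a\neq b$, it leaves a single $x$, or the pair $a_\pm$ with $b=p+\om$. Then \eqref{three} gives $\Delta_x=0$, by Lemma \ref{coeff}(b) and (c) respectively.

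\step{Step 6: Cells with four new vertices.} Write a nonconstant cell as $W(a,z,y,z')$ with $a\neq z'$. By \eqref{R1} it is known unless $\theta_a\theta_y=\theta_z\theta_{z'}$. In that case $z,y,z'$ are not all equal, by \eqref{distinct}.

Use \eqref{R3} with $s=p$ and any old $w$. The cells on the right side have at most three new vertices. On the left side only the terms with $x$ new and $\theta_x=\theta_a$ are unknown. So there is a single unknown term, or there is the pair $a_\pm$ and $z=z'=p+\om$. Lemma \ref{coeff}(b),(c) finishes the proof.\qed

\subsection{Type $E_6$}
Here $X$ is not self-dual, and we work with the Bratteli diagram. Let $\La_n$ label the summands of $X^{\ot n}$. If $\E(y,x)\neq0$, we call $y$ a predecessor of $x$, and $x$ a successor of $y$. The edges from $\La_{n-1}$ to $\La_n$ are matched separately for each $n$.

Fold $P$ onto $\La_k$ by the unshifted affine Weyl group of level $k$. As in Lemma \ref{parent}(b), this preserves the relation $x-y\in\mathcal O$. So every sum of $n$ weights of $X$ folds into $\La_n$. In particular $\bar x\in\La_{n-1}$ for $x\in\La_n$.

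It also follows that two weights $y,y'\in\La_n$ which differ by a root have a common predecessor in $\La_{n-1}$. Indeed, let $\beta=y-y'$ be positive, and write $y$ as a sum of $n$ weights of $X$. As $(y,\beta)>0$, one of them, say $\ga$, has $(\ga,\beta)=1$. Then we can take the folding of $y-\ga$.

Recall that $X\ot X^*=\1+V_{\tilde\al}+V_{\om_1+\om_6}$. Let $p\neq z$ be in $\La_n$. If $p-z$ is not a root, they have at most one common successor. If it is a root, their common successors differ pairwise by roots, and so do their common predecessors. By Lemma \ref{children} we conclude:
\begin{equation}\label{two}
\text{at most two successors of $z$ are children of $p$, and their twists differ.}
\end{equation}

\begin{theorem}\label{Esix}
In type $E_6$ the edges of the Bratteli diagram can be matched so that $\si$ is known on all blocks.
\end{theorem}

\pf We use induction on $n$, and for fixed $n$ on the length of $p\in\La_{n-1}$. We must treat the blocks $B(y,a)$ with $y\in\La_{n-2}$ and $a$ a child of $p$. Write $\si(y,a)$ for the matrix of $\si$ on this block. Match the edges $(p,a)$ arbitrarily.

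Let $z\neq p$ be a predecessor of $a$ in $\La_{n-1}$. The crossings give isomorphisms between $\Hom(V_z,V_p\ot X\ot X^*)$ and $\Hom(V_z,V_p\ot X^*\ot X)$. These spaces have bases indexed by the common successors $x$, and by the common predecessors $y\in\La_k$. Up to dimensions and twists, the matrix entries are $\si(y,x)_{zp}$ and $\si(y,x)_{pz}$. Composing two crossings gives the identity or the double braiding $\Omega$ on the second space.

Suppose $p-z$ is a root. We claim that $\Omega_{yy'}$ is known for $y,y'\in\La_{n-2}$. The operator $\Omega$ is a scalar plus a multiple of the rank one projection belonging to $V_{\tilde\al}$. The full twist of the three tensor factors is a scalar. So the eigenvalues of $\Omega\,{\rm diag}(\theta_y)$ are the numbers $\theta_x^{-1}$, times a known constant. As the $\theta_y$ are distinct, this characteristic polynomial determines the diagonal entries $\Omega_{yy}$.

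For $y\neq y'$, the entry $\Omega_{yy'}$ is an entry of the rotation of $\Omega$, acting on $Z=\Hom(V_{y'},V_y\ot X\ot X^*)$. This rotation is the same element of $\End(X\ot X^*)$ in both categories. Indeed, $1$, $e$ and the double braiding of either sign form a basis. For the right sign, the traces of their products with the rotation are invariants of framed unknots, Hopf links and trefoils. These are closures of 2-braids.

So it suffices to know the rank one projection $\Pi$ on $Z$ which belongs to $V_{\tilde\al}$. Let $w\in\La_{n-3}$ be a common predecessor of $y$ and $y'$. Take a nontrivial combination of the two crossings $X\ot X^*\to X^*\ot X$ which annihilates $V_{\om_1+\om_6}$. Its row $w$ is known, and it is proportional to the rows of $\Pi$. It is nonzero, by Corollary \ref{nonzero}(a), \eqref{JM} and $\theta_p\neq\theta_z$. In the same way we know a nonzero vector in the range of $\Pi$. This determines $\Pi$ and proves the claim.

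By \eqref{two} and the argument of Step 0, the products $\si(y,a)_{zp}\,\si(y',a)_{pz}$ are now known for all $y,y'\in\La_{n-2}$. If $p-z$ is not a root, this follows without using $\Omega$. The product for $y=y'=\bar z$ is nonzero. So we can match the edge $(z,a)$ such that all the factors are known. By Lemma \ref{longblock}, every block $B(y,a)$ with middle vertex $p$ is then known.

Finally assume that $p$ is not a middle vertex of $B(y,a)$. Let $s$ be the parent of one of its middle vertices. Then $s$ is a predecessor of $p$, so $s\neq y$. For each middle vertex $z'$, the relation $\si_2\si_1\si_2^{\pm1}=\si_1^{\pm1}\si_2\si_1$ on the paths from $\bar y$ to $a$ gives
$$\sum_z\si(s,a)_{pz}\,\si(\bar y,z)_{sy}\,\si^{\pm1}(y,a)_{zz'}=\sum_v\si^{\pm1}(\bar y,p)_{sv}\,\si(v,a)_{pz'}\,\si(\bar y,z')_{vy}.$$
The right side is known. By induction on $|s|$ and Lemma \ref{parent}(a), only the terms with $\bar z=s$ are unknown on the left. By \eqref{two} there are at most two of them, with distinct twists. Their coefficients are nonzero by Corollary \ref{nonzero}(a). So the two equations determine them.\qed

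\begin{corollary}\label{generated}
For the types and levels of Section \ref{generators}, the subcategories generated by $X$ and $X'$ are ribbon equivalent, by a functor which preserves labels.
\end{corollary}

\pf The matchings identify the path spaces $\Hom(V_\la,X^{\ot n})$ of the two categories as braid group representations. Apply Lemma \ref{tower}, with $r=3$ for $E_6$ and $r=2$ otherwise.\qed

\section{Proof of the Main Theorem}

\subsection{Hecke and BMW algebras}\label{classical}
In the exceptional types $X$ generates $\Ca$. So Corollary \ref{generated} proves part (a) for them, apart from the lowest levels. If $\g$ is simply laced and $k=1$, the category is pointed and hence determined by its twists.

The following cases are covered by the method of \cite{KW} and \cite{TW}. In the types $A_r$ and $C_r$, and in type $B_r$ with $k\geq2$, let $X$ be the vector representation. For $B_r$, $F_4$ and $G_2$ at level 1, and for $E_8$ at levels 2 and 3, there is a self-dual generator $X$ of dimension less than 2. Its fusion graph is $A_3$ or a tadpole with 2 or 5 vertices.

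In all these cases $\si$ satisfies a Hecke, BMW or Temperley-Lieb skein relation, with the same coefficients in $\Ca$ and $\Ca'$. So every word in the $\si_i^{\pm1}$ and, for self-dual $X$, the $e_i$ has the same trace in both categories. In $\Ca$ these words span $\End(X^{\ot n})$ (\cite{WH}, \cite{WB}). This algebra therefore is the quotient of the algebra of words by the radical of the trace. The image of the words in $\End(X'^{\ot n})$ maps onto this quotient. By counting dimensions we get isomorphisms $\phi_n$.

We apply Lemma \ref{tower} to $\1\subset X^{\ot2}$ in the self-dual cases, and to $\1\subset X^{\ot(r+1)}$ in type $A_r$. In the latter case the corresponding summand of $X'^{\ot(r+1)}$ centralizes $X'$, so it is trivial by modularity. This proves (a), except in the types $B_r$ and $D_r$ with $k\geq2$.

\subsection{Spinors}
In these remaining cases we have an equivalence $F:\Ca_0\to\Ca'_0$ between the subcategories of non-spinor objects. We pass to the whole categories by an argument modeled on \cite{LKW}.

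Let $S$ be the unitary $S$-matrix, $s=\om_r$ a spinor weight and $J=V_{k\om_1}$. The invertible object $J$ has monodromy $1$ with $\Ca_0$ and $-1$ with the spinor objects. As $J\ot V_s\not\cong V_s$, it follows that $\sum_{\nu\in\Ca_0}|S_{\nu s}|^2=\frac12$.

We check that $S_{F(\nu)s}=S_{\nu s}$. For $D_r$ the functor preserves labels. For $B_r$ at level 2 it fixes $\1$ and $J$, and $S_{\nu s}=0$ for the other $\nu\in\Ca_0$.

For $B_r$ with $k>2$ it again preserves labels. Indeed, the $\phi_n$ induce an automorphism of the Bratteli diagram which preserves twists and the inclusions of level $n-2$ into level $n$. Let $y$ be a vertex at level $n-1$. By \eqref{alcove} and \eqref{distinct}, two summands of $V_y\ot X$ have equal twists only if they are $y\pm\varepsilon_1$ and $(y,\varepsilon_1)=k/2\geq2$. In terms of Young diagrams for $O(2r+1)$, the vertex $y-\varepsilon_1$ then arises by removing a box. So it already occurs at level $n-2$. By induction the automorphism is trivial.

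Now $A=\bigoplus_{\nu\in\Ca_0}V_\nu\boxtimes F(V_\nu)^*$ is a connected \'etale algebra in $\Ca\boxtimes\Ca'^{\,\rm rev}$, of dimension $\frac12\dim\Ca$. By \cite{KO} its local modules form a modular category $\mathcal M$ of global dimension 4, and restriction intertwines the $S$-matrices. So
$$\sum_{N}d_N\,[N:V_s\boxtimes V_s'^*]=2\sum_{\nu\in\Ca_0}S_{\nu s}\overline{S_{F(\nu)s}}=1,$$
where $N$ runs through the simple objects of $\mathcal M$. Hence $V_s\boxtimes V_s'^*$ occurs in an invertible object $N$, which must have twist 1.

The object $j=(J\boxtimes\1)\ot A\cong(\1\boxtimes J')\ot A$ of $\mathcal M$ has order 2. Its monodromy is $1$ with itself and $-1$ with $N$. So $N$ and $j$ generate $\mathcal M$. As $N^{\ot2}$ centralizes both, it is trivial. Therefore $A\oplus N$ is a Lagrangian algebra in $\Ca\boxtimes\Ca'^{\,\rm rev}$.

Both factors of each summand of $N$ are spinor objects, by the monodromy with $j$. So $A\oplus N$ meets $\Ca\boxtimes\1$ and $\1\boxtimes\Ca'^{\,\rm rev}$ only in $\1$. By \cite{DNO}, Theorem 3.6, such a Lagrangian algebra comes from a braided equivalence $\Ca\to\Ca'$. This finishes the proof of (a).

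\subsection{Classification by fusion rules}\label{fusionrules}
Let now $\Ca'$ be any ribbon fusion category with the fusion rules of $\Ca$. Denote its twists by $\theta'$ and its dimensions by $d'$. It is graded by $P/Q$. Twisting it by the abelian 3-cocycle of a quadratic form $f$ on $P/Q$ multiplies $\theta'$ by $f$ and does not change $d'$.

\begin{lemma}\label{dims}
If $\theta'=\theta$, then $\Ca'$ is braided equivalent to the twist of $\Ca$ by a character $\chi:P/Q\to\{\pm1\}$. This holds at every level.
\end{lemma}

\pf Whether an object is transparent depends only on twists and fusion rules. So $\Ca'$ is modular. Hence $\sum d'_\mu\theta_\mu[V_\mu]$ has the same absolute value under all characters of the fusion ring, namely that of the Gauss sum of $\Ca'$.

As $d'$ is a character, $d'_\mu=S_{\mu\eta}/S_{0\eta}$ for some $\eta$, where $S$ is the matrix of $\Ca$. The values in question then have modulus
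$$\frac{|(STS)_{\eta\nu}|}{S_{0\eta}S_{0\nu}}=\frac{|S_{\eta\nu}|}{S_{0\eta}S_{0\nu}}.$$
By unitarity of $S$ we get $|S_{\eta\nu}|=S_{0\nu}$ for all $\nu$. So $V_\eta$ is invertible, and $d'=\chi d$ for a character $\chi$ of $P/Q$. It is real because $d'$ is. Change the spherical structure by $\chi$, and then twist by the quadratic form $\chi$. The result has the modular data of $\Ca$, and part (a) applies.\qed

\smallskip
Part (b) of the Main Theorem follows from this lemma and the next result.

\begin{proposition}
If $k$ is large, some Galois conjugate of $\theta'$ equals $f\theta$ for a quadratic form $f$ on $P/Q$.
\end{proposition}

\pf Assume that $V_\nu$ occurs exactly once in $V_{\la}\ot V_{\mu}\ot V_{\eta}$. Let $\nu_1,\nu_2,\nu_3$ label the summands of the three pairwise products through which it factors. The full twist is the product of three double braidings, so
$$\theta'_\nu\theta'_\la\theta'_\mu\theta'_\eta=\theta'_{\nu_1}\theta'_{\nu_2}\theta'_{\nu_3}.$$
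For $\nu=\la+\mu+\eta$ this shows that $\theta'$ extends to a function on $P$ for which $b(\la,\mu)=\theta'_{\la+\mu}/\theta'_\la\theta'_\mu$ is a bicharacter. For $(\la,\mu,\eta)=(\om_j,\om_i,\om_i)$ and $\nu=\om_j+2\om_i-\al_i$, with $j\neq i$, it gives $b(\om_j,\al_i)=1$. As $b$ is symmetric, there is a complex number $u$ with $b(\la,\al_i)=e^{2u(\la,\al_i)}$ for all $\la$ and $i$. Write
$$\theta'_\la=f(\la)e^{u(\la,\la+2\rho)}.$$
Then $f(\la-\al_i)=\zeta_if(\la)$ with constants $\zeta_i$.

Let now $X=V'_{\om_i}$. Let $c_0,c_1$ be the eigenvalues of $\si$ on $V'_{2\om_i}$ and $V'_{2\om_i-\al_i}$. On the two-dimensional space $R=\Hom(V'_{3\om_i-\al_i},X^{\ot3})$ the full twist is a scalar, with determinant $(c_0c_1)^6$. Expressed by twists, this says $\zeta_i^2=\zeta_i^3$. So $f$ is a function on $P/Q$. It is a quadratic form, because dual objects have equal twists.

Let $L\in\{1,2,3\}$ be the lacing number of $\g$ and $t=e^{2u/L}$. For $\Ca$ this number is $e^{2\pi i/L\ell}$. It remains to show that $t$ is a primitive $L\ell$-th root of unity.

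Let $\ga=w\om_i$ and $\beta=w\al_i$, with $w$ in the Weyl group. The only possible middle vertices of $B(\la,\la+2\ga-\beta)$ are $\la+\ga$ and $\la+\ga-\beta$, and $c_1$ is always an eigenvalue on this block. First take $\beta=\tilde\al$, and $\la$ far from the walls of the Weyl chamber with $(\la,\tilde\al)=k$. Then only the second middle vertex lies in $\La_k$. So $\si=c_1$ on the block, and \eqref{JM} becomes $e^{2u\ell}=1$. This means $t^{L\ell}=1$.

Next let $\beta$ be the highest short root. Let $\la$ run through the weights for which all four vertices lie in $\La_k$. The twists of the two middle vertices have the quotient $t^n$, where $n=\langle\la+\rho,\beta^\vee\rangle$. These $n$ fill an interval of length $k-O(1)$ if $L=1$, and of length $2k-O(1)$ if $L>1$. For large $k$ this exceeds $L\ell/2$.

Hence, if $t$ were not primitive, the two twists would agree for some $\la$. By \eqref{JM}, $\si^2$ would be a scalar on that block, so $t^{2}=c_0^2/c_1^2=1$. The full twist on $R$ would then be $c_0^6$. But it equals $c_0^6t^{-3}$, so $t=1$. Thus $\theta'=1$ on $Q$, and the corresponding subcategory would be symmetric. Its Frobenius-Perron dimensions would be integers. This is false for large $k$, as that of $V_{\tilde\al}$ lies strictly between $\dim\g-1$ and $\dim\g$.\qed

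\section{Related results and applications}

\subsection{Earlier reconstruction theorems}
For the types $A$, $C$ and $G_2$, and for the non-spinor parts in the types $B$ and $D$, the papers \cite{KW}, \cite{TW}, \cite{Co} and \cite{MW2} classify categories directly from their fusion rules. The new cases here are the spin groups, $F_4$, $E_6$, $E_7$ and $E_8$. Theorems \ref{selfdual} and \ref{Esix} are rigidity statements for path representations, of the kind proved for $G_2$ in \cite{MW1}. A crossing relation as in Lemma \ref{skein} appears in \cite{MST}. We did not need to know whether such relations evaluate all closed diagrams, nor whether braids generate $\End(X^{\ot n})$.

\subsection{Conformal field theory}
Part (a) extends at once to Galois conjugates. Consider a rational vertex operator algebra or conformal net whose representation category is modular. If its modular data are Galois conjugate to those of some $\Ca(\g,k)$, then this category is the corresponding conjugate of $\Ca(\g,k)$. No braiding matrices have to be computed. For affine vertex algebras, whose modularity is proved in \cite{Hu}, this gives another proof of the known equivalence with quantum groups going back to \cite{Fi}. In the orthogonal types, the description of spinor centralizer algebras in \cite{Wdual} carries over to every category with these modular data.

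\subsection{What remains open}
We have not determined the possible twists below the level $k_0(\g)$. By Lemma \ref{dims}, part (b) holds at any level at which they are the expected ones. We have also not treated categories without a braiding, or the fusion rules at roots of unity whose order is not divisible by the lacing number.

\end{document}
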